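\documentclass[11pt,a4paper,oneside]{book}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\newtheorem{lem}{Lemma}[chapter]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\scl}[2]{\langle#1,#2\rangle}
\newcommand{\dscl}[2]{\langle\!\langle#1,#2\rangle\!\rangle}
\newcommand{\ket}[1]{\lvert#1\rangle}
\newcommand{\bra}[1]{\langle#1\rvert}
\newcommand{\A}{\mathcal A}
\newcommand{\Res}{\mathcal R}
\newcommand{\rr}{\mathbb R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{\bf DISTANCES IN QUANTUM NETWORKS\\[2ex]
\large The round complexity of set disjointness and of the diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
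\maketitle
\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

A computation spread over a network meets two obstacles: a signal takes
time to travel, and a link carries only a few bits at once. When one
simply ships data, the two costs add, and $n$ bits cross a line of $d$
links in about $n+d$ rounds. Quantum mechanics sometimes allows much less
to be sent. Two parties holding subsets of $\{1,\dots,n\}$ can decide
whether these are disjoint with $\Theta(\sqrt n)$ qubits
\cite{AA,Razborov}. But this saving is obtained through a long dialogue,
and every reply pays the travel time again. It is then no longer clear how
the two obstacles combine.

A basic test case is the computation, by a network of $N$ nodes, of its own
diameter $D$. In the CONGEST model each link carries $O(\log N)$ bits per
round, and $\tilde\Omega(N)$ rounds are needed \cite{FHW}. Le Gall and
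Magniez \cite{LGM} showed that with qubits $\tilde O(\sqrt{ND})$ rounds
suffice. They proved a matching lower bound when each node has
polylogarithmic memory, and left the general case open. Their argument goes
through \emph{set disjointness on a line}, where the two sets are held at
the ends of a path of length $d$. With no assumption on the memory, the
best bounds known to us are those of Magniez and Nayak \cite{MN}, namely
$\tilde\Omega((nd^2)^{1/3}+\sqrt n)$ for the line and
$\tilde\Omega((ND^2)^{1/3}+\sqrt N)$ for the diameter. These authors also
showed that their exponent is optimal in a related query model, which left
room for faster protocols. We close this gap by showing that the upper
bounds are the right ones.

The use of a slowly varying observable is suggested by noncommutative
geometry. Connes' formula
\cite{Connes} measures a distance without following any path: one asks how
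much an observable of bounded gradient can vary between two states.
Martinetti's thesis \cite{Martinetti} turns this formula into a means of
computation on discrete spaces. There one projects onto subalgebras,
interpolates linearly between the sheets of a discrete space, and obtains
Pythagorean relations. One also finds that the square of the distance on
three points is an electrical resistance. Our proof has loose analogues of these steps. For a
protocol, we build an observable that varies slowly when qubits are
moved and that must vary by a fixed amount if the answer is correct.

The line shows how this works. Give to node $j\in\{0,\dots,d\}$ the height
$j/d$, and to every qubit the height of the node that holds it. Suppose
each link carries one qubit in each direction. In one round at most $2d$
heights change, each by $1/d$, so the vector of all heights moves by at
most $\sqrt{2/d}$ in Euclidean norm. Qubits that stay in memory contribute
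nothing, however many they are. Our main theorem says that in a protocol
for disjointness this vector travels a total length $\Omega(\sqrt n)$.
Hence $\Omega(\sqrt{nd})$ rounds are needed.

We obtain the following results. All the lower bounds allow arbitrary
memory and arbitrary prior entanglement.
\begin{itemize}
\item Set disjointness on a line of $d$ links, each carrying $b$ qubits per
round, takes $\Theta(d+\sqrt{nd/b})$ rounds (Theorem \ref{line}).
\item Computing the diameter in the quantum CONGEST model takes
$\tilde\Theta(\sqrt{ND})$ rounds (Theorem \ref{diameter}).
\item For two parties exchanging at most $r$ messages, disjointness takes
$\Theta(n/r+\sqrt n)$ qubits (Theorem \ref{twopoints}). This removes the
logarithmic factors from the bound of Braverman, Garg, Ko, Mao and
Touchette \cite{BGKMT}.
\item On any network, disjointness takes $\Omega(\sqrt{n\Res})$ rounds,
where $\Res$ is the effective resistance between the two parties. For $n$
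large compared with the network, this is attained up to logarithmic factors
(Corollary \ref{resistance} and Proposition \ref{wave}).
\end{itemize}

The first chapter defines protocols and the distance on a network, and
states the main theorem. The second concerns a pair of states: we
approximate the operator that sends one to the other by operators acting on
part of the system, and compute the error. In the third chapter these
approximations are interpolated along the network, which proves the
theorem. The last chapter treats the examples listed above.

Hilbert spaces are finite dimensional, except for an idealization in
Section \ref{general}. Scalar products are antilinear in the first
variable. The constants in $O,\Omega,\Theta$ are absolute, and a tilde
hides polylogarithmic factors.

\chapter{Quantum network}

We use the usual synchronous model \cite{LGM,MN}. It is convenient to keep
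the set of qubits fixed, so that sending a message changes the position of
some qubits and leaves the state vector alone.

\section{Protocols}

Let $V$ be a finite set of nodes with two distinguished elements $A\neq B$,
called Alice and Bob. They receive $x\in\{0,1\}^n$ and $y\in\{0,1\}^n$
respectively.

\begin{defi}
A protocol with $T$ rounds consists of a finite set $Q$ of qubits, position
maps $\pi_0,\dots,\pi_T:Q\to V$, and unitaries $U_0,\dots,U_T$, where $U_t$
is a tensor product over $v\in V$ of unitaries acting on $\pi_t^{-1}(v)$.
The input is written on qubits $X_1,\dots,X_n\in\pi_0^{-1}(A)$ and
$Y_1,\dots,Y_n\in\pi_0^{-1}(B)$. The other qubits start in a fixed unit
vector $\eta$. One applies $U_T\cdots U_0$ and measures a designated qubit
$o$. The protocol solves disjointness if, for all $x,y$, the outcome is
$\bigvee_ix_iy_i$ with probability at least $2/3$.
\end{defi}

Round $t$ is the passage from $\pi_{t-1}$ to $\pi_t$. The size of $Q$ is
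unrestricted, $\eta$ may be entangled across all the nodes, and $o$ may sit
at any node. Intermediate measurements and shared randomness are included
by purification.

A \emph{network} is a connected graph on $V$ whose edges have positive
integer capacities $c_{uv}=c_{vu}$. We put $c_{uv}=0$ when there is no
edge. A protocol runs on the network if, for $u\neq v$, at most $c_{uv}$
qubits go from $u$ to $v$ in each round.

\section{The distance}

\subsection{Distance on a network}

Let functions $\varphi:V\to\rr$ act as diagonal matrices, and take as Dirac
operator the matrix $\mathsf D$ with entries $\sqrt{c_{uv}}$. Put
\[
\mathcal E(\varphi)\doteq
\tfrac12\Tr\big([\mathsf D,\varphi]^*[\mathsf D,\varphi]\big)
=\sum_{\{u,v\}}c_{uv}\,(\varphi(u)-\varphi(v))^2
\]
and
\begin{equation}\label{dist}
\dist(A,B)\doteq
\sup\{\abs{\varphi(A)-\varphi(B)}\;:\;\mathcal E(\varphi)\leq1\}.
\end{equation}
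By Dirichlet's principle \cite{DS}, $\dist(A,B)^2$ is the effective
resistance $\Res$ between $A$ and $B$ for the conductances $c_{uv}$.

On two or three nodes the real antisymmetric matrix $[\mathsf D,\varphi]$
has rank at most two, so $\mathcal E(\varphi)=\norm{[\mathsf D,\varphi]}^2$.
Then (\ref{dist}) is exactly Connes' distance, and one recovers the
resistance formula of \cite{IKM,Martinetti}. On more nodes, (\ref{dist}) is
the variant in which the Hilbert--Schmidt norm replaces the operator norm.

\subsection{Length of a protocol}

\begin{defi}
The length of a protocol with respect to $\varphi:V\to\rr$ is
\[
L(\varphi)\doteq\sum_{t=1}^T
\norm{\varphi\circ\pi_t-\varphi\circ\pi_{t-1}}_2,
\]
where $\norm{\cdot}_2$ is the Euclidean norm of $\rr^Q$.
\end{defi}

Causality alone gives a first bound.

\begin{lem}\label{causal}
If a protocol solves disjointness, then
$L(\varphi)\geq\frac12\abs{\varphi(A)-\varphi(B)}$. If it runs on a
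network, then $T$ is at least half the graph distance from $A$ to $B$.
\end{lem}

\begin{proof}
Call chain a sequence of nodes $v_0,\dots,v_T=\pi_T(o)$ such that, for each
$t$, either $v_{t-1}=v_t$ or some qubit goes from $v_{t-1}$ to $v_t$ in
round $t$. Conjugate the output observable successively by
$U_T,\dots,U_0$. The result acts only on qubits whose initial position is
the origin of a chain. Since the answer depends on both $x$ and $y$, there
is a chain from $A$ and a chain from $B$. Along any chain,
$\sum_t\abs{\varphi(v_t)-\varphi(v_{t-1})}\leq L(\varphi)$. Both claims
follow from the triangle inequality.
\end{proof}

The main theorem, proved in Chapter \ref{product}, gains a factor of order
$\sqrt n$.

\begin{thm}\label{main}
For every protocol that solves disjointness and every $\varphi:V\to\rr$,
\[
L(\varphi)\geq\frac{\sqrt n}{3000}\,\abs{\varphi(A)-\varphi(B)}.
\]
\end{thm}

\begin{cor}\label{resistance}
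A protocol that solves disjointness on a network has
\[
T\geq\frac{\sqrt n}{5000}\,\dist(A,B)=\frac{\sqrt{n\Res}}{5000}.
\]
\end{cor}

\begin{proof}
The capacity constraints give
$L(\varphi)\leq T\sqrt{2\mathcal E(\varphi)}$. Apply Theorem \ref{main} and
take the supremum in (\ref{dist}).
\end{proof}

\section{Entropy}\label{entropy}

Write $H(\rho\|\sigma)\doteq\Tr\rho(\ln\rho-\ln\sigma)$ for the relative
entropy and $I(E;F|G)$ for the conditional mutual information, in natural
units. We use the following standard facts, all found in \cite{Wilde}.
\begin{enumerate}
\item[(E1)] Relative entropy does not increase under a partial trace.
\item[(E2)] $I(E;F|G)$ is nonnegative and symmetric in $E,F$. It does not
increase when a channel is applied to $E$, it is at most $2\ln\dim F$, and
it obeys the chain rule $I(EE';F|G)=I(E';F|G)+I(E;F|GE')$.
\item[(E3)] In a state
$\sum_{x,y}\nu(x,y)\ket{xy}\bra{xy}_{EE'}\otimes\rho^{xy}_G$ one has
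\[
I(E;G|E')=\sum_{x,y}\nu(x,y)\,H(\rho^{xy}\|\rho^{\bullet y}),
\qquad \rho^{\bullet y}\doteq\sum_x\nu(x|y)\rho^{xy}.
\]
\end{enumerate}

\chapter{Two states}

If two pure states look alike outside a set $S$ of qubits, then an operator
acting on $S$ nearly sends one to the other. This consequence of Uhlmann's
theorem underlies the lower bounds of \cite{JRS,MN}. Its error is governed
by all the information stored outside $S$. We need to control instead how
the operator \emph{changes} when $S$ is enlarged, in terms of the
information carried by the added qubits only. For this we choose the
operator to be an orthogonal projection.

Writing relative entropy as an integral of quadratic minimization problems
is a classical idea, found in the work of Kosaki \cite{Kosaki} and Petz
\cite{Petz}. Carlen and Vershynina \cite{CV} used such a representation to
obtain remainder terms in (E1). The form we need is proved in full below.

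\section{Projection onto a subalgebra}

Fix two unit vectors $\psi_0,\psi_1$ of a finite system of qubits, and put
$w\doteq\ket{\psi_1}\bra{\psi_0}$. For a set $S$ of qubits, let $\A_S$ be
the algebra of operators acting on $S$, and let
\[
\delta_S\doteq H\big(\Tr_S\ket{\psi_0}\bra{\psi_0}\;\big\|\;
\Tr_S\ket{\psi_1}\bra{\psi_1}\big)
\]
be the relative entropy seen from outside $S$. For $0<\theta<1$ define on
operators the positive semidefinite Hermitian form
\begin{equation}\label{form}
\scl{c}{a}_\theta\doteq(1-\theta)\scl{c\psi_0}{a\psi_0}
+\theta\scl{a^*\psi_1}{c^*\psi_1},
\end{equation}
with seminorm $\norm{\cdot}_\theta$. Note that $\norm{w}_\theta=1$ and
$\scl{c}{w}_\theta=\scl{c\psi_0}{\psi_1}$.

\begin{prop}\label{projection}
One can associate to $\psi_0,\psi_1$ and $S$ a bounded continuous family
$a_S(\theta)\in\A_S$, $0<\theta<1$, with the following properties.

1) $\scl{c}{w-a_S(\theta)}_\theta=0$ for all $c\in\A_S$.

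2) The operator $\bar a_S\doteq\int_0^1a_S(\theta)\,d\theta$ has norm at
most $1$.

3) $\displaystyle\int_0^1\norm{w-a_S(\theta)}_\theta^2\,
\frac{d\theta}{1-\theta}=\delta_S$.

4) Let $U$ be the tensor product of a unitary on $S$ and a unitary on its
complement. Replacing $\psi_0,\psi_1$ by $U\psi_0,U\psi_1$ replaces
$a_S(\theta)$ by $Ua_S(\theta)U^*$.
\end{prop}

\begin{proof}
Take Schmidt decompositions across $S$ and its complement $S^c$,
\[
\psi_1=\sum_k\sqrt{\lambda_k}\,e_k\otimes e_k',\qquad
\psi_0=\sum_l\sqrt{\mu_l}\,f_l\otimes f_l',\qquad \lambda_k,\mu_l>0.
\]
Let $\rho_1,\rho_0$ be the reduced states on $S$. Put
$G_{kl}\doteq\scl{f_l'}{e_k'}$ and
$G\doteq\sum G_{kl}\ket{e_k}\bra{f_l}$. The matrix $(G_{kl})$ is a
submatrix of a unitary matrix, so $\norm G\leq1$. Define
\[
a_S(\theta)\doteq\sum_{k,l}
\frac{\sqrt{\lambda_k\mu_l}}{\theta\lambda_k+(1-\theta)\mu_l}\,
G_{kl}\,\ket{e_k}\bra{f_l}.
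\]
This is the unique solution of
\begin{equation}\label{normal}
(1-\theta)\,a\rho_0+\theta\,\rho_1a=\Tr_{S^c}w
\end{equation}
such that $a=s_1as_0$, where $s_j$ is the support projection of $\rho_j$.
It therefore does not depend on the chosen decompositions, and 4) follows.

1) For $c,a\in\A_S$ one has
\[
\scl{c}{a}_\theta=\Tr\, c^*\big((1-\theta)a\rho_0+\theta\rho_1a\big),
\qquad \scl{c}{w}_\theta=\Tr\big(c^*\Tr_{S^c}w\big),
\]
the traces being taken on $S$. So 1) is equation (\ref{normal}).

2) For $\lambda,\mu>0$,
\[
\int_0^1\frac{d\theta}{\theta\lambda+(1-\theta)\mu}
=\int_0^\infty\frac{d\tau}{(\lambda+\tau)(\mu+\tau)}.
\]
Hence $\bar a_S=\int_0^\infty F_1(\tau)\,G\,F_0(\tau)\,d\tau$ with
$F_j(\tau)\doteq\rho_j^{1/2}(\rho_j+\tau)^{-1}$. Since
$\int_0^\infty F_j(\tau)^2d\tau=s_j$, the Cauchy--Schwarz inequality gives
\[
\abs{\scl{\xi}{\bar a_S\zeta}}\leq
\int_0^\infty\norm{F_1(\tau)\xi}\,\norm{F_0(\tau)\zeta}\,d\tau
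\leq\norm\xi\,\norm\zeta .
\]

3) Complete $(e_k')$ and $(f_l')$ to orthonormal bases, with weight zero
for the new vectors, and extend $G_{kl}$ accordingly. Then
$\sum\abs{G_{kl}}^2\lambda_k=\sum\abs{G_{kl}}^2\mu_l=1$. Below we omit the
terms with $G_{kl}=0$ or $\lambda_k=\mu_l=0$. By 1),
\begin{align*}
\norm{w-a_S(\theta)}_\theta^2&=1-\scl{a_S(\theta)}{w}_\theta\\
&=\sum_{k,l}\abs{G_{kl}}^2\Big((1-\theta)\lambda_k+\theta\mu_l
-\frac{\lambda_k\mu_l}{\theta\lambda_k+(1-\theta)\mu_l}\Big)\\
&=\theta(1-\theta)\sum_{k,l}\abs{G_{kl}}^2
\frac{(\lambda_k-\mu_l)^2}{\theta\lambda_k+(1-\theta)\mu_l}.
\end{align*}
Taylor's formula for $u\mapsto u\ln u$ at $u=\lambda$ reads
\[
\int_0^1\frac{\theta\,(\lambda-\mu)^2}{\theta\lambda+(1-\theta)\mu}\,d\theta
=\mu\ln\frac\mu\lambda-\mu+\lambda ,
\]
both sides being $+\infty$ if $\lambda=0<\mu$. The integral in 3) is thus
$\sum\abs{G_{kl}}^2\mu_l\ln(\mu_l/\lambda_k)$, which is $\delta_S$.
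\end{proof}

\section{Pythagorean relations}

For families of operators depending on $\theta$, put
\[
\dscl{c}{a}\doteq\int_0^1\scl{c(\theta)}{a(\theta)}_\theta\,
\frac{d\theta}{1-\theta}.
\]
This is a positive semidefinite form on the bounded continuous families
with $\dscl cc<\infty$. By (\ref{form}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{domination}
\Big\lVert\int_0^1c(\theta)\psi_0\,d\theta\Big\rVert^2
\leq\int_0^1\norm{c(\theta)\psi_0}^2d\theta\leq\dscl cc .
\end{equation}

\begin{lem}\label{pythagoras}
Suppose $\delta_S<\infty$.

1) If $S\subset S'$, then
$\dscl{a_{S'}-a_S}{a_{S'}-a_S}=\delta_S-\delta_{S'}$.

2) If $S\subset S'\cap P$ and $S'\cup P\subset P'$, then
\[
\abs{\dscl{a_{S'}-a_S}{a_{P'}-a_P}}\leq
(\delta_{S'\cap P}-\delta_{S'})^{1/2}\,(\delta_P-\delta_{S'\cup P})^{1/2}.
\]
\end{lem}

\begin{proof}
All the sets contain $S$, so all the entropies are finite by (E1).

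1) For each $\theta$ the decomposition
$w-a_S=(w-a_{S'})+(a_{S'}-a_S)$ is orthogonal, because the second term lies
in $\A_{S'}$. Integrate and use Proposition \ref{projection}.3.

2) By Proposition \ref{projection}.1, the increment $a_{P'}-a_P$ is
orthogonal to $\A_P$ for each $\theta$, and $\A_P$ contains
$a_{S'\cap P}-a_S$. Likewise $a_{P'}-a_{S'\cup P}$ is orthogonal to
$\A_{S'\cup P}$, which contains $a_{S'}-a_{S'\cap P}$. Therefore
\[
\dscl{a_{S'}-a_S}{a_{P'}-a_P}
=\dscl{a_{S'}-a_{S'\cap P}}{a_{S'\cup P}-a_P}.
\]
Conclude by the Cauchy--Schwarz inequality and 1).
\end{proof}

Both factors in 2) correspond to adding the same qubits, those of
$S'\setminus P$. In particular the two increments are orthogonal when
$S'\subset P$. On a line, this means that messages crossing different links
in the same direction contribute orthogonally, which is the origin of the
factor $\sqrt d$.

\chapter{Product of the inputs}\label{product}

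We now build the observable that proves Theorem \ref{main}. The general
plan is that of Jain, Radhakrishnan and Sen \cite{JRS}. On a coordinate
where $x_i=y_i=0$, an operator on Alice's side switches $x_i$ on, and an
operator on Bob's side switches $y_i$ on. Each is defined from disjoint
inputs only, yet at the start their product creates an intersection. The
distribution of the purifying registers between the two sides is taken from
Touchette's direct sum argument \cite{Touchette}. What we add is the choice
of the operators and their interpolation over all the level sets of a
function.

Until the last section, $W$ is an arbitrary unitary acting on $Q$.

\section{The states}

For each $j$ add two reference qubits $X_j',Y_j'$, on which the protocol
never acts, and write $Z_j\doteq X_j'Y_j'$. For bits $u,v$ let
\[
\ket{uv}_j\doteq\ket u_{X_j}\ket u_{X_j'}\ket v_{Y_j}\ket v_{Y_j'},\qquad
\Omega_j\doteq\frac{\ket{00}_j+7\ket{10}_j+7\ket{01}_j}{\sqrt{99}} .
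\]
Thus $\Omega_j$ purifies the distribution $\nu(0,0)=1/99$,
$\nu(1,0)=\nu(0,1)=49/99$. Define
\[
\Psi\doteq W\Big(\eta\otimes\bigotimes_j\Omega_j\Big),\qquad
\psi_i^{uv}\doteq
W\Big(\eta\otimes\ket{uv}_i\otimes\bigotimes_{j\neq i}\Omega_j\Big),
\]
\[
\psi_i^A\doteq\frac{\psi_i^{00}+7\psi_i^{10}}{\sqrt{50}},\qquad
\psi_i^B\doteq\frac{\psi_i^{00}+7\psi_i^{01}}{\sqrt{50}} .
\]
For the coordinate $i$, the reference qubits are divided into
\[
E_i^A\doteq Z_{<i}\cup\{X_i'\}\quad\text{and}\quad
E_i^B\doteq Z_{>i}\cup\{Y_i'\}.
\]
Given $S\subset Q$, apply the previous chapter to the pair
$(\psi_0,\psi_1)=(\psi_i^{00},\psi_i^A)$ and the set $S\cup E_i^A$. Denote
the results by $a_{i,S}$, $\bar a_{i,S}$ and $\delta^A_{i,S}$. The pair
$(\psi_i^{00},\psi_i^B)$ and the set $S\cup E_i^B$ give in the same way
$b_{i,S}$, $\bar b_{i,S}$ and $\delta^B_{i,S}$.

\begin{lem}\label{budget}
The numbers $\delta^A_{i,S}$ are finite, and for $S\subset S'\subset Q$,
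\[
\sum_{i=1}^n\big(\delta^A_{i,S}-\delta^A_{i,S'}\big)
\leq144\,\abs{S'\setminus S}.
\]
The same holds for $\delta^B$.
\end{lem}

\begin{proof}
Let $\rho^{uv}_{i,S}$ be the reduced state of $\psi_i^{uv}$ on
$(Q\setminus S)\cup Z_{>i}$. In $\psi_i^{00}$ and $\psi_i^A$ the qubit
$Y_i'$ is in the state $\ket0$. Tracing out $X_i'$ removes the cross terms
of $\psi_i^A$. Hence
\[
\delta^A_{i,S}=H\big(\rho^{00}_{i,S}\,\big\|\,
\tfrac1{50}\rho^{00}_{i,S}+\tfrac{49}{50}\rho^{10}_{i,S}\big)<\infty .
\]
Put $M\doteq S'\setminus S$ and $C\doteq Q\setminus S'$. Let $I$ denote
information in the state $\Psi$, and $\hat I$ information in the state
obtained from $\Psi$ by measuring $Z_i$ in the standard basis. By (E3),
\[
\hat I(X_i';MCZ_{>i}|Y_i')=\sum_{u,v}\nu(u,v)\,
H(\rho^{uv}_{i,S}\|\rho^{\bullet v}_{i,S}),
\]
and the term $u=v=0$ is $\delta^A_{i,S}/99$. The same formula with $S'$ in
place of $S$ gives $\hat I(X_i';CZ_{>i}|Y_i')$. Subtract the two formulas.
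By (E1) every term of the difference is nonnegative, so by (E2)
\[
\frac{\delta^A_{i,S}-\delta^A_{i,S'}}{99}
\leq\hat I(X_i';M|CZ_{>i}Y_i')
\leq\hat I(Z_i;M|CZ_{>i})\leq I(Z_i;M|CZ_{>i}).
\]
By the chain rule the right hand sides add up to
$I(Z_1\cdots Z_n;M|C)\leq2\abs M\ln2$, and $198\ln2<144$. For $\delta^B$,
exchange $X'$ with $Y'$ and reverse the order of the indices.
\end{proof}

\section{Interpolation}

\subsection{One side}

We extend the construction from subsets of $Q$ to functions
$g:Q\to[0,1]$ by
\[
\alpha_i(g)\doteq\int_0^1\bar a_{i,\{g>s\}}\,ds,\qquad
\beta_i(g)\doteq\int_0^1\bar b_{i,\{g>s\}}\,ds .
\]
These are finite convex combinations of contractions. The operator
$\alpha_i(g)$ acts on $\{g>0\}\cup E_i^A$, and $\beta_i(g)$ acts on
$\{g>0\}\cup E_i^B$.

\begin{prop}\label{oneside}
If $0\leq g\leq g'\leq1$, then
\[
\sum_{i=1}^n\norm{(\alpha_i(g')-\alpha_i(g))\psi_i^{00}}^2
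\leq144\,\norm{g'-g}_2^2 .
\]
The same holds for $\beta$.
\end{prop}

\begin{proof}
Put $S_s\doteq\{g>s\}$, $S_s'\doteq\{g'>s\}$ and
$\Delta_{i,s}\doteq a_{i,S_s'}-a_{i,S_s}$. Write $\dscl\cdot\cdot_i$ for
the form attached to $(\psi_i^{00},\psi_i^A)$. Inequality
(\ref{domination}) applied to $\int_0^1\Delta_{i,s}\,ds$ gives
\begin{equation}\label{gram}
\norm{(\alpha_i(g')-\alpha_i(g))\psi_i^{00}}^2\leq
\int_0^1\!\!\int_0^1\abs{\dscl{\Delta_{i,s}}{\Delta_{i,u}}_i}\,ds\,du .
\end{equation}
Let $u\leq s$. Then $S_s\subset S_s'\cap S_u$ and
$S_s'\cup S_u\subset S_u'$, and these inclusions persist when $E_i^A$ is
added to every set. By Lemma \ref{pythagoras}.2,
\[
\abs{\dscl{\Delta_{i,s}}{\Delta_{i,u}}_i}\leq
\big(\delta^A_{i,S_s'\cap S_u}-\delta^A_{i,S_s'}\big)^{1/2}
\big(\delta^A_{i,S_u}-\delta^A_{i,S_s'\cup S_u}\big)^{1/2}.
\]
Sum over $i$, and use the Cauchy--Schwarz inequality and Lemma
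\ref{budget}:
\[
\sum_i\abs{\dscl{\Delta_{i,s}}{\Delta_{i,u}}_i}
\leq144\,\abs{S_s'\setminus S_u}
=144\,\abs{\{q\in Q:\ s,u\in[g(q),g'(q))\}} .
\]
The outer expressions are symmetric in $s$ and $u$, so the bound holds for
all pairs. The double integral of the last one is
$144\sum_q(g'(q)-g(q))^2$. Together with (\ref{gram}) this proves the
claim. The proof for $\beta$ is identical.
\end{proof}

\subsection{Both sides}

Let $h:Q\to[-1,1]$, and write $h_\pm\doteq\max(\pm h,0)$. Qubits of negative
height are given to Alice and qubits of positive height to Bob. The
observable announced in the introduction is
\begin{equation}\label{Phi}
\Phi_W(h)\doteq\frac1n\sum_{i=1}^n
\scl{\psi_i^{11}}{\alpha_i(h_-)\,\beta_i(h_+)\,\psi_i^{00}} .
\end{equation}

\begin{prop}\label{lipschitz}
For all $h,h':Q\to[-1,1]$,
\[
\abs{\Phi_W(h)-\Phi_W(h')}\leq\frac{24}{\sqrt n}\,\norm{h-h'}_2 .
\]
\end{prop}

\begin{proof}
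Let $k(q)$ be the point closest to $0$ in the segment between $h(q)$ and
$h'(q)$. Then $k_\pm\leq h_\pm$ and $k_\pm\leq h'_\pm$. The operators
$\alpha_i(h_-)$ and $\alpha_i(k_-)$ act on $\{h<0\}\cup E_i^A$, so they
commute with $\beta_i(h_+)$. Hence
\begin{multline*}
\alpha_i(h_-)\beta_i(h_+)-\alpha_i(k_-)\beta_i(k_+)\\
=\beta_i(h_+)\big(\alpha_i(h_-)-\alpha_i(k_-)\big)
+\alpha_i(k_-)\big(\beta_i(h_+)-\beta_i(k_+)\big).
\end{multline*}
Apply this to $\psi_i^{00}$. The left factors are contractions, so
Proposition \ref{oneside} and the Cauchy--Schwarz inequality in $i$ give
\[
\abs{\Phi_W(h)-\Phi_W(k)}\leq\frac{12}{\sqrt n}
\big(\norm{h_--k_-}_2+\norm{h_+-k_+}_2\big).
\]
The same holds with $h'$ in place of $h$. The four functions
$h_\pm-k_\pm$, $h'_\pm-k_\pm$ are nonnegative and their sum is
$\abs{h-h'}$. The sum of their squared norms is thus at most
$\norm{h-h'}_2^2$, and the sum of their norms is at most
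$2\norm{h-h'}_2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We may assume $\varphi(A)\neq\varphi(B)$ and, after an affine change,
$\varphi(A)=-1$ and $\varphi(B)=1$. Truncating $\varphi$ to $[-1,1]$ does
not increase $L(\varphi)$, so we also assume $\abs\varphi\leq1$. Put
\[
h_t\doteq\varphi\circ\pi_t,\qquad W_t\doteq U_t\cdots U_0,\qquad
W_{-1}\doteq1 .
\]
We compute the observable at the start, check that local operations leave
it unchanged, and bound it at the end.

\medskip
1) Take $W=1$. Let $u_i$ be the operator on $X_iX_i'$ given by
$50^{-1/2}(\ket{00}+7\ket{11})\bra{00}$, and let $v_i$ be the same operator
on $Y_iY_i'$. Then $u_i\psi_i^{00}=\psi_i^A$ and
$u_i^*\psi_i^A=\psi_i^{00}$. For the pair $(\psi_i^{00},\psi_i^A)$ this
means that $\norm{w-u_i}_\theta=0$. If $S$ contains $X_i$, then
$u_i\in\A_{S\cup E_i^A}$. By Proposition \ref{projection}.1 the operator
$a_{i,S}(\theta)$ is a closest point to $w$ in this algebra, so
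$\norm{w-a_{i,S}(\theta)}_\theta=0$ and
$a_{i,S}(\theta)\psi_i^{00}=u_i\psi_i^{00}$.

Since $h_0(X_i)=-1$ and $h_0(Y_i)=1$, it follows that
\[
\alpha_i((h_0)_-)\psi_i^{00}=u_i\psi_i^{00}
\quad\text{and likewise}\quad
\beta_i((h_0)_+)\psi_i^{00}=v_i\psi_i^{00}.
\]
As $v_i$ commutes with $\alpha_i((h_0)_-)$,
\begin{equation}\label{start}
\Phi_{W_{-1}}(h_0)=\frac1n\sum_i\scl{\psi_i^{11}}{v_iu_i\psi_i^{00}}
=\frac{49}{50}.
\end{equation}

2) Every level set of $(h_t)_\pm$ is a union of sets $\pi_t^{-1}(v)$, so
$U_t$ is a tensor product across it. By Proposition \ref{projection}.4,
passing from $W_{t-1}$ to $W_t$ conjugates $\alpha_i((h_t)_-)$ and
$\beta_i((h_t)_+)$ by $U_t$. It also multiplies both vectors in (\ref{Phi})
by $U_t$. Therefore
\begin{equation}\label{invariance}
\Phi_{W_t}(h_t)=\Phi_{W_{t-1}}(h_t),\qquad 0\leq t\leq T .
\end{equation}

3) Take $W=W_T$. Let $h_*$ agree with $h_T$, except that $h_*(o)=0$. Let
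$\Pi$ be the projection onto the value $1$ of the output qubit. It commutes
with the contraction
$\Gamma_i\doteq\alpha_i((h_*)_-)\beta_i((h_*)_+)$, which does not act on
$o$.

The reference qubits hold a copy of the input, so
$p_i^{uv}\doteq\norm{\Pi\psi_i^{uv}}^2$ is an average of acceptance
probabilities on classical inputs. These inputs are all disjoint for
$\psi_i^{00}$ and all intersecting for $\psi_i^{11}$. Thus
$p_i^{00}\leq1/3$ and $p_i^{11}\geq2/3$, and
\[
\abs{\scl{\psi_i^{11}}{\Gamma_i\psi_i^{00}}}\leq
\sqrt{p_i^{11}p_i^{00}}+\sqrt{(1-p_i^{11})(1-p_i^{00})}.
\]
The right hand side is
$\cos\big(\arcsin\sqrt{p_i^{11}}-\arcsin\sqrt{p_i^{00}}\big)$, which is
largest for $p_i^{00}=1/3$ and $p_i^{11}=2/3$. Hence
\begin{equation}\label{end}
\abs{\Phi_{W_T}(h_*)}\leq\frac{2\sqrt2}{3}.
\end{equation}

Now apply Proposition \ref{lipschitz} to $(h_{t-1},h_t)$ with $W=W_{t-1}$
for $1\leq t\leq T$, and to $(h_T,h_*)$ with $W=W_T$. Since
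$\norm{h_T-h_*}_2\leq1$, equations (\ref{start}), (\ref{invariance}) and
(\ref{end}) give
\[
\frac1{30}\leq\frac{49}{50}-\frac{2\sqrt2}3
\leq\frac{24}{\sqrt n}\,\big(L(\varphi)+1\big).
\]
By Lemma \ref{causal}, $L(\varphi)\geq1$. So
$L(\varphi)\geq\sqrt n/1440\geq2\sqrt n/3000$, as claimed.
\hfill$\blacksquare$

\chapter{Examples}

We apply the theorem to two nodes, to a line, and to the diameter, and then
return to arbitrary networks.

The upper bounds in the first two examples are standard consequences of a
theorem of Aaronson and Ambainis \cite{AA}: two parties can solve
disjointness on $m$ coordinates, with bounded error, by exchanging
$O(\sqrt m)$ qubits. We may assume that this protocol never errs on
disjoint inputs. Indeed, pad $m$ to a power of two and locate a candidate
intersection by halving, with error at most $2^{-j}/3$ at depth $j\geq1$.
This costs $\sum_jO(j\sqrt{m2^{-j}})=O(\sqrt m)$ qubits, and the candidate
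is then checked directly. Consequently, if the coordinates are cut into
blocks, one can run the protocol on all the blocks at once and take the OR
of the answers.

\section{Two-point network}

For protocols with $r$ messages, Jain, Radhakrishnan and Sen \cite{JRS}
proved the lower bound $\Omega(n/r^2)$ on the number of qubits. Braverman
et al.\ \cite{BGKMT} improved it to $\tilde\Omega(n/r)$.

\begin{thm}\label{twopoints}
If a two-party protocol solves disjointness with messages of
$c_1,\dots,c_r$ qubits, then $\sum_t\sqrt{c_t}\geq\sqrt n/3000$. The
communication complexity of disjointness with at most $r\geq1$ messages is
$\Theta(n/r+\sqrt n)$.
\end{thm}

\begin{proof}
Take $\varphi(A)=0$ and $\varphi(B)=1$ in Theorem \ref{main}, so that
$L(\varphi)=\sum_t\sqrt{c_t}$. The lower bound follows because
$\sum_tc_t$ is at least $L(\varphi)$ and at least $L(\varphi)^2/r$.

For the upper bound we may assume $r\leq\sqrt n$. If $r$ is below a
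suitable constant, Alice sends $x$. Otherwise use blocks of size
$m=\Theta(r^2)$, small enough for the protocol on one block to fit in $r$
messages. The total is $O(\sqrt m\cdot n/m)=O(n/r)$ qubits.
\end{proof}

In particular this gives a proof of Razborov's bound $\Omega(\sqrt n)$
\cite{Razborov} that uses no approximation by polynomials.

\section{The line}

Let $V=\{0,\dots,d\}$ with $A=0$ and $B=d$, consecutive nodes being joined
by a link of capacity $b$.

\begin{thm}\label{line}
For all $n,d,b\geq1$, the number of rounds needed to solve disjointness on
the line is $\Theta(d+\sqrt{nd/b})$, with or without prior entanglement.
\end{thm}

\begin{proof}
Here $\Res=d/b$. Corollary \ref{resistance} gives
$T\geq\sqrt{nd/b}/5000$, and Lemma \ref{causal} gives $T\geq d/2$.

Conversely, pad the inputs with zeros and cut them into $bd$ blocks of size
$m=\lceil n/(bd)\rceil$. Run the two-party protocol on all the blocks, one
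qubit per block at a time. Each of the $O(\sqrt m)$ stages carries $bd$
qubits from one end to the other, which takes at most $2d$ rounds by
pipelining. The total is $O(d\sqrt m)=O(d+\sqrt{nd/b})$.
\end{proof}

This does not conflict with the faster algorithm found in \cite{MN} for a
query model with two oracles. In that model the whole workspace passes
freely from one oracle to the other, whereas our proof uses the capacity of
every link.

\section{The diameter}

In the quantum CONGEST model the graph is itself the input. Each of its $N$
nodes initially knows $N$, its own name and its neighbours. Each edge
carries $b$ qubits per round in each direction, the standard choice being
$b=\Theta(\log N)$. The nodes may share an entangled state that does not
depend on the edges. A designated node must output the diameter with
probability at least $2/3$. Le Gall and Magniez \cite{LGM} proved that
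$\tilde O(\sqrt{ND})$ rounds suffice on graphs of diameter $D$; see also
\cite{vAdV}.

\begin{thm}\label{diameter}
Let $N\geq16$ and $4\leq D\leq N/(6\log_2N)$. Any quantum algorithm that
distinguishes $N$-node graphs of diameter $D-1$ from those of diameter $D$
needs
\[
\Omega\Big(\sqrt{\frac{ND}{b\log N}}\Big)
\]
rounds, whatever the memory of the nodes. For $b=\Theta(\log N)$ and all
$4\leq D<N$, computing the diameter of graphs of diameter at most $D$ takes
$\tilde\Theta(\sqrt{ND})$ rounds.
\end{thm}

The reduction follows \cite{LGM} and rests on the binary gadget of Abboud,
Censor-Hillel and Khoury \cite{ACK}. We include it for completeness.

\begin{proof}
Put $n\doteq\lfloor N/4\rfloor$, $m\doteq\lceil\log_2N\rceil$ and
$d\doteq D-3$. Take $k\doteq2m+2$ disjoint paths of length $d$, named
$P_A$, $P_B$ and $P_{j,\epsilon}$ for $1\leq j\leq m$,
$\epsilon\in\{0,1\}$. Join their left ends into a clique, and their right
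ends into another. Add vertices $\ell_i$ and $r_i$ for $1\leq i\leq n$.
Writing $i_j$ for the $j$th binary digit of $i$, join
\begin{itemize}
\item $\ell_i$ to the left ends of $P_B$ and of all the $P_{j,i_j}$, and
also to the left end of $P_A$ if $x_i=0$;
\item $r_i$ to the right ends of $P_A$ and of all the $P_{j,1-i_j}$, and
also to the right end of $P_B$ if $y_i=0$.
\end{itemize}
Since $k\leq3\log_2N$, this uses $2n+k(d+1)\leq N$ vertices. Join each
remaining vertex to all the left ends.

A path from $\ell_i$ to $r_{i'}$ has length at least $d+2$. Equality is
possible exactly when one of the $k$ paths is attached to both vertices. If
$i\neq i'$, a digit where they differ provides such a path. If $i=i'$,
there is one exactly when $x_i=0$ or $y_i=0$. Otherwise the distance is
$d+3$, using one edge of a clique.

All other distances are at most $d+2$. Indeed, any two vertices of the $k$
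paths lie on a cycle of length $2d+2$. A vertex outside these paths is
within distance $2$ of every path end on its own side, and of every other
outside vertex on that side. Finally the remaining vertices reach every
$r_i$ through $P_A$. So the diameter is $D-1$ if $x$ and $y$ are disjoint,
and $D$ if they are not.

An algorithm on this graph is simulated, round for round, on a line of
length $d$ and capacity $kb$. Node $u$ of the line simulates the vertices
in position $u$ on the $k$ paths. Alice also simulates the outside vertices
on the left, and Bob those on the right. The edges that depend on $x$ are
internal to Alice, and those that depend on $y$ are internal to Bob.
Theorem \ref{line} gives $T=\Omega(\sqrt{nd/(kb)})$, which is the first
claim.

The second claim follows from the first and from the upper bound of
\cite{LGM}. When $D>N/(6\log_2N)$, apply the first claim to the largest
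admissible value of $D$, which loses a factor $O(\sqrt{\log N})$.
\end{proof}

\section{Arbitrary network}\label{general}

It remains to see that the distance (\ref{dist}) is the right quantity on
any network. The protocol below combines the encoding of sets in coherent
states \cite{TLL} with the relation between quantum walks and electrical
flows \cite{Belovs}. For each coordinate, Alice applies a voltage if
$x_i=1$ and Bob grounds his node if $y_i=1$. A current builds up only when
both do so.

\begin{prop}\label{wave}
Let $K\doteq2\sum_{\{u,v\}}c_{uv}$ and $n\geq2$. Disjointness can be solved
on the network, without prior entanglement, in
$O\big((\sqrt{n\Res}+K)\log^3n\big)$ rounds.
\end{prop}

\begin{proof}
If $n<100K$, Alice sends $x$ to Bob in $O(K)$ rounds. Assume $n\geq100K$,
and suppose first that there is at most one intersection.

1) \emph{The ideal protocol.} Replace each edge by $c_{uv}$ parallel edges
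of capacity one. An arc is a pair $(v,e)$ where $v$ is an end of the edge
$e$, so there are $K$ arcs. For each arc $(v,e)$, the node $v$ holds a
register of $n$ bosonic modes, one per coordinate. The state will always be
coherent, described for each $i$ by a vector of amplitudes $z_i\in\rr^K$.
We use two standard facts. Affine isometries of the real amplitudes are
implemented by unitaries, up to a phase. The photon number of a coherent
state is a Poisson variable, whose mean is the squared norm of the
amplitudes.

Put $\varepsilon\doteq n^{-1/2}$. Alice prepares
$z_i=\varepsilon x_i\mathbf1$ and distributes the registers. In one step,
each node transforms the amplitudes $z$ of coordinate $i$ on its own arcs
by
\[
z\mapsto\begin{cases}
2\varepsilon x_i-z&\text{at }A,\\
-z&\text{at }B,\text{ if }y_i=1,\\
2\bar z-z&\text{in all other cases,}
\end{cases}
\]
where $\bar z$ is their mean. Then the two registers of each edge are
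exchanged. After $t_*\doteq\lceil\sqrt{n\Res}\,\rceil$ steps, Alice
collects the registers and subtracts the initial amplitudes. She announces
an intersection if she detects a photon.

If $x_iy_i=0$, the vector $z_i$ never changes. Suppose $x_i=y_i=1$. Let
$\varphi:V\to[0,1]$ be the potential with $\varphi(A)=1$ and $\varphi(B)=0$
that is harmonic elsewhere. For an edge $e$ with ends $v,v'$ put
\[
\gamma(v,e)\doteq\varphi(v)-\varphi(v'),\qquad
\sigma(v,e)\doteq\tfrac12(\varphi(v)+\varphi(v')).
\]
Then $\norm\gamma_2^2=2/\Res\leq K$, and $\gamma$ has mean zero on the arcs
of each node other than $A$ and $B$. Consider
$\zeta_t\doteq\varepsilon(\sigma-t\gamma)$. On this vector every node $v$
acts by $z\mapsto2\varepsilon\varphi(v)-z$, which yields
$\varepsilon(\sigma+(t+1)\gamma)$. The exchange then yields $\zeta_{t+1}$.
A step is an isometry and
$\norm{\zeta_0-\varepsilon\mathbf1}_2\leq\varepsilon\sqrt K$. So after $t$
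steps
\[
\norm{z_i-\varepsilon\mathbf1+\varepsilon t\gamma}_2
\leq2\varepsilon\sqrt K\leq\tfrac15 .
\]
Since $n\Res\geq200$, the number $\varepsilon t_*\norm\gamma_2$ lies
between $\sqrt2$ and $1.6$. Thus $\norm{z_i-\varepsilon\mathbf1}_2$ stays
below $2$ and ends above $1$. Alice detects a photon with probability at
least $1-e^{-1}$ if there is one intersection, and never if there is none.

2) \emph{Finite messages.} In the ideal protocol each register has mean
photon number at most $1+(\varepsilon+2)^2\leq10$. By Markov's inequality
it contains more than $J$ photons with probability at most $e^{10}2^{-J}$.
Before sending a register, test whether it has more than $J$ photons, and
if so replace it by the vacuum. Each test changes the ideal state by
$O(2^{-J/2})$ in trace norm. Since $\Res\leq K\leq n$, there are
$K(t_*+2)=O(n^2)$ tests. For a suitable $J=O(\log n)$, the output
distribution therefore changes by at most $n^{-3}$.

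A truncated register has dimension at most $(n+1)^J$, so it fits in
$O(\log^2n)$ qubits, and every node now applies a channel between finite
dimensional spaces. One step takes $O(\log^2n)$ rounds. Distribution and
collection take $O(K\log^2n)$ rounds, by pipelining along a spanning tree.

3) \emph{Several intersections.} For each
$j=1,\dots,\lceil\log_2n\rceil+1$, Alice keeps each of her elements
independently with probability $2^{-j}$ and runs the protocol above. If
there are $s\geq1$ intersections, one of these values has
$1/4\leq s2^{-j}\leq1/2$. For this value exactly one intersection survives
with probability at least $s2^{-j}(1-s2^{-j})\geq3/16$. Repeat each value
of $j$ twenty times, and announce an intersection if some run does. On
intersecting inputs the error is at most $(1-3/32)^{20}<1/3$. On disjoint
inputs it is at most $20(\log_2n+2)n^{-3}<1/3$.
\end{proof}

With Corollary \ref{resistance}, this shows that for $n\geq K^2/\Res$ the
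round complexity of disjointness on any network is
$\tilde\Theta(\sqrt n\,\dist(A,B))$.

\chapter*{Conclusion}
\addcontentsline{toc}{chapter}{Conclusion}

Memory at the intermediate nodes does not speed up set disjointness on a
line, and the algorithm of Le Gall and Magniez for the diameter is optimal
up to logarithmic factors. The reason is that the observable (\ref{Phi}) is
unchanged by local operations and responds only to the motion of qubits.
Averaging over the level sets of a function makes messages at different
heights add in quadrature. The best choice of this function is the
optimization problem that defines the distance.

Some questions remain. The bounds for two parties and for the line are
tight up to constants, but for the diameter we have not determined the
logarithmic factors. On a general network, Proposition \ref{wave} loses a
power of $\log n$ and has an additive term $K$. Some additive term is
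necessary by Lemma \ref{causal}, and we do not know the complexity when $n$
is small compared with the network. Finally, the proof uses that a single
coordinate can change the answer. It would be interesting to find the
corresponding inequality for other two-party functions, and for inputs
shared among more than two nodes.

\begin{thebibliography}{99}

\bibitem{AA} S. Aaronson, A. Ambainis, \emph{Quantum search of spatial
regions}, Theory Comput. \textbf{1} (2005) 47--79.

\bibitem{ACK} A. Abboud, K. Censor-Hillel, S. Khoury, \emph{Near-linear
lower bounds for distributed distance computations, even in sparse
networks}, Proc. DISC 2016.

\bibitem{vAdV} J. van Apeldoorn, T. de Vos, \emph{A framework for
distributed quantum queries in the CONGEST model}, Proc. PODC 2022.

\bibitem{Belovs} A. Belovs, \emph{Quantum walks and electric networks},
arXiv:1302.3143.

\bibitem{BGKMT} M. Braverman, A. Garg, Y. K. Ko, J. Mao, D. Touchette,
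\emph{Near-optimal bounds on the bounded-round quantum communication
complexity of disjointness}, SIAM J. Comput. \textbf{47} (2018) 2277--2314.

\bibitem{CV} E. A. Carlen, A. Vershynina, \emph{Recovery map stability for
the data processing inequality}, J. Phys. A \textbf{53} (2020) 035204.

\bibitem{Connes} A. Connes, \emph{Compact metric spaces, Fredholm modules,
and hyperfiniteness}, Ergodic Theory Dynam. Systems \textbf{9} (1989)
207--220.

\bibitem{DS} P. G. Doyle, J. L. Snell, \emph{Random walks and electric
networks}, Mathematical Association of America, 1984.

\bibitem{FHW} S. Frischknecht, S. Holzer, R. Wattenhofer, \emph{Networks
cannot compute their diameter in sublinear time}, Proc. SODA 2012.

\bibitem{IKM} B. Iochum, T. Krajewski, P. Martinetti, \emph{Distances in
finite spaces from noncommutative geometry}, J. Geom. Phys. \textbf{37}
(2001) 100--125.

\bibitem{JRS} R. Jain, J. Radhakrishnan, P. Sen, \emph{A lower bound for
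the bounded round quantum communication complexity of set disjointness},
Proc. FOCS 2003.

\bibitem{Kosaki} H. Kosaki, \emph{Relative entropy of states: a variational
expression}, J. Operator Theory \textbf{16} (1986) 335--348.

\bibitem{LGM} F. Le Gall, F. Magniez, \emph{Sublinear-time quantum
computation of the diameter in CONGEST networks}, Proc. PODC 2018.

\bibitem{MN} F. Magniez, A. Nayak, \emph{Quantum distributed complexity of
set disjointness on a line}, ACM Trans. Comput. Theory \textbf{14} (2022).

\bibitem{Martinetti} P. Martinetti, \emph{Distances en g\'eom\'etrie non
commutative}, doctoral thesis, Universit\'e de Provence, 2001,
arXiv:math-ph/0112038.

\bibitem{Petz} D. Petz, \emph{Quasi-entropies for finite quantum systems},
Rep. Math. Phys. \textbf{23} (1986) 57--65.

\bibitem{Razborov} A. A. Razborov, \emph{Quantum communication complexity
of symmetric predicates}, Izv. Math. \textbf{67} (2003) 145--159.

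\bibitem{Touchette} D. Touchette, \emph{Quantum information complexity},
Proc. STOC 2015.

\bibitem{TLL} D. Touchette, B. Lovitz, N. L\"utkenhaus, \emph{Practical
quantum appointment scheduling}, Phys. Rev. A \textbf{97} (2018) 042320.

\bibitem{Wilde} M. M. Wilde, \emph{Quantum information theory}, 2nd ed.,
Cambridge University Press, 2017.

\end{thebibliography}

\newpage\thispagestyle{empty}

\noindent{\bf Summary:} We prove that a quantum protocol deciding whether
two subsets of $\{1,\dots,n\}$, held at two nodes of a network, are
disjoint needs $\Omega(\sqrt{n\Res})$ rounds, where $\Res$ is the effective
resistance between these nodes. Memory and prior entanglement are
unrestricted. The proof uses a slowly varying observable, as does the dual
description of distance in noncommutative geometry, and rests on a Pythagorean identity for relative
entropy.

It follows that set disjointness on a line of length $d$ and capacity $b$
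takes $\Theta(d+\sqrt{nd/b})$ rounds, and that computing the diameter $D$
of an $N$-node network in the quantum CONGEST model takes
$\tilde\Theta(\sqrt{ND})$ rounds. This closes the gap left by Le Gall and
Magniez and by Magniez and Nayak. For two parties and $r$ messages, the
same inequality gives the optimal bound of $\Theta(n/r+\sqrt n)$ qubits.

\bigskip
\noindent{\bf Keywords:} distance, effective resistance, relative entropy,
quantum communication, set disjointness, CONGEST model.

\end{document}
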